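\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\DD}{\mathbb{D}^{\infty}}
\newcommand{\p}{\partial}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\asl}{\widehat{sl(2,\mathbb{R})}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\fin}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{A unitary principal series for $\widehat{sl(2,\mathbb{R})}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain irreducible unitary representations of $\asl$ with any nonzero central charge, which integrate to the loop group and depend on a continuous parameter. Their generators are the currents of Frenkel and Zeitlin, realized over a quasi-invariant measure for which no divergences occur. We also show that the renormalized Hermitian forms of those authors are indefinite for all values of the parameters.
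\end{abstract}
\maketitle

\section{Introduction}

The principal series of $SL(2,\R)$ acts on half-densities on the projective line. Its affine counterpart should act on half-densities on the space of loops in the projective line, with values in a Fock module. The infinitesimal formulas for such an action go back to Wakimoto \cite{wak} and to Feigin and E.~Frenkel \cite{ff}. The difficulty is to find a Hilbert space on which they make sense.

I.~Frenkel and Zeitlin \cite{fz} took up this problem, motivated by the continuous series of the quantum group $U_q(sl(2,\R))$. Building on \cite{z1}, they wrote down currents $J^3,J^{\pm}$ over a Gaussian measure on loops. The correlators of these currents diverge. The main theorems of \cite{fz} say that, after a renormalization depending on parameters $\mu_k$, the correlators define $\asl$-modules with a Hermitian form. Whether some choice of the parameters makes the form positive is asked in \cite{fz} and again in \cite{z2}.

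The related constructions known to us do not settle this. The unitary representations of Gelfand, Graev and Vershik \cite{ggv}, and the unitary highest weight modules for this real form \cite{jk}, \cite{cp}, have zero central charge. Dai and Zhu \cite{dz} obtained a degenerate principal series for a central extension of $SL_n(\R((t)))$, but its center acts by positive scalars, so it is not unitary. Quasi-invariant measures and the associated unitary representations have been studied extensively for loops in compact groups: see \cite{mm}, \cite{lea}, \cite{pick} and the recent work of Baverez \cite{bav}.

We prove two things. First, the question of \cite{fz} has a negative answer: the renormalized forms for $J^3,J^\pm$ are always indefinite. Second, the same currents do have a unitary realization once the measure is changed. We construct a probability measure $\nu$ on loops such that, for every central charge $\kappa>0$ and every $p\in\R$, the currents act without renormalization on a dense subspace of $L_2(\nu)\otimes F_{\kappa,p}$, where $F_{\kappa,p}$ is the Fock module. This action integrates to a projective unitary representation of the smooth loop group. The representations are irreducible and pairwise inequivalent. Reversing the circle gives the negative central charges.

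The idea behind the measure is the following. A loop of M\"obius transformations multiplies the small oscillations of a loop $x$ by its derivative at $x(u)$. If the amplitude of the oscillations is deterministic, the law of large numbers detects this factor. We therefore make the amplitude random, and draw it afresh on successive blocks of scales from wider and wider distributions. The width gives quasi-invariance, and the independence of the blocks gives ergodicity.

Several of our tools are borrowed. The expansion of a random loop in tent functions is that of L\'evy and Ciesielski. The entropy computation uses a triangular case of Ramer's change of variables \cite{ram}. The central extension is treated through the Polyakov--Wiegmann form, as in \cite{mick}. Proving irreducibility by recovering multiplication operators from quadratic expressions in the generators is a method used by Kosyak for regular representations \cite{kos}.

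Section 2 describes the currents, proves that the renormalized forms are indefinite (Theorem 2.1) and integrates the currents to a group cocycle. Section 3 constructs the measure. Section 4 contains the main results: unitarity and integrability (Theorem 4.1), and irreducibility (Theorem 4.2).

\section{The currents and their cocycle}

\noindent{\bf 2.1. Definitions.}
Let $S^1=\R/2\pi\mathbb{Z}$. The sign $\oint$ stands for $\frac1{2\pi}\int_{S^1}$, and $\delta(u)=\sum_ne^{inu}$. The distance $|u-u'|$ is normalized so that $S^1$ has length $1$, and $\|\cdot\|_{2/3}$ is the norm of the H\"older space $C^{2/3}$. We put
$$X=C^{2/3}(S^1,\R)/2\pi\mathbb{Z},$$
with the $\sigma$-algebra generated by the functions $\alpha^\pm(u)=e^{\pm ix(u)}$. Every $x\in X$ is a limit of smooth loops in $C^{3/5}$, and $C^{3/5}$ embeds continuously in the Sobolev space $H^{1/2}$.

Fix $\kappa>0$ and $p\in\R$. Let $F_{\kappa,p}$ be the completed Fock module of the algebra $[\rho_n,\rho_m]=2\kappa n\delta_{n,-m}$, with $\rho_n^*=\rho_{-n}$, $\rho_0=p$, and $\rho_nvac_p=0$ for $n>0$. Put $\rho(u)=\sum_n\rho_ne^{inu}$ and $\rho(\ell)=\oint\ell\rho\,du$. Then\footnote{The relation $[\rho(u),\rho(u')]=-2i\kappa\delta'(u-u')$ is the one used in the proof of Proposition 4.2 of \cite{fz}, and the currents close only with this sign. It requires $e^{inu}$ in the mode expansion, where $e^{-inu}$ is printed in \cite{fz}.}
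\begin{equation}\label{weyl}
[\rho(\ell_1),\rho(\ell_2)]=-2i\kappa\oint\ell_1d\ell_2,\qquad
W(\ell_1)W(\ell_2)=e^{i\kappa\oint\ell_1d\ell_2}W(\ell_1+\ell_2),
\end{equation}
where $W(\ell)=e^{-i\rho(\ell)}$ for real $\ell\in H^{1/2}$. We use three standard facts. The unitary operators $W(\ell)$ are strongly continuous in $\ell$. They act irreducibly. If $F^N$ is the subspace with at most $N$ particles, then $(\ell,\Psi)\mapsto\rho(\ell)\Psi$ is a bounded map $H^{1/2}\times F^N\to F^{N+1}$.

We realize the loop algebra of $sl(2,\R)$ as the space $\mathfrak g$ of functions
$$v(u,y)=f_0(u)+f_1(u)\cos y+f_2(u)\sin y,\qquad f_i\in C^\infty(S^1,\R),$$
viewed as vector fields $v\,\p_y$, so that $[v,w]=vw_y-wv_y$. For any function $w(u,y)$ we write $w[x](u)=w(u,x(u))$. The derivative of a functional of $x$ in the direction $v[x]$ is denoted by $\p_v$. Put $\hat v=2f_0-v$ and
$$A_v(x)=-\oint du\int_0^{x(u)}\hat v_u(u,y)\,dy .$$
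This is a function on $X$, equal to $\oint\hat v[x]\,dx$ for smooth $x$. Also $\p_vA_w=-\oint(v\hat w_u)[x]\,du$.

Suppose that a measure $\nu$ on $X$ has an integration by parts formula $\int\p_v\Phi\,d\nu=\int\Phi\beta_v\,d\nu$. The currents are then
\begin{equation}\label{J}
J(v)=L_v-i\rho(v_y[x])-i\kappa A_v,\qquad L_v=-\p_v+\tfrac12\beta_v .
\end{equation}
We extend them complex-linearly and put $J^\pm(f)=J(fe^{\pm iy})$, $J^3(f)=2J(f)$. If $h(u)$ denotes $i\,\delta/\delta x(u)$ acting on half-densities, this reads
\begin{equation}\label{JFZ}
J^\pm=\tfrac i2(h\alpha^\pm+\alpha^\pm h)\pm\kappa\p_u\alpha^\pm\pm\rho\alpha^\pm,\qquad
J^3=2ih-2\kappa\alpha^-\p_u\alpha^+ .
\end{equation}
These are the currents of \cite[Section 4.1]{fz}. Their commutation relations rest on the following identity.

\head{Proposition 2.1.} {\it Let $v,w\in\mathfrak g$ have coefficients $f_i,\tilde f_i$. For every $x\in X$,
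$$2\oint v_y[x]\,dw_y[x]+(\p_vA_w-\p_wA_v)-A_{[v,w]}=2\oint(f_1d\tilde f_1+f_2d\tilde f_2-f_0d\tilde f_0).$$}

\noindent{\bf Proof.} By continuity we may take $x$ smooth. By bilinearity, antisymmetry and complex conjugation, four cases suffice. The three terms on the left are:
$$\begin{array}{c|c|c|c}
v,\ w&\text{first}&\text{second}&\text{third}\\ \hline
f,\ \tilde f&0&-2\oint f\tilde f'&0\\
f,\ \tilde fe^{iy}&0&\oint(f\tilde f)'e^{ix}&i\oint f\tilde fe^{ix}x'\\
fe^{iy},\ \tilde fe^{iy}&\oint(f'\tilde f-f\tilde f')e^{2ix}&\oint(f\tilde f'-f'\tilde f)e^{2ix}&0\\
fe^{iy},\ \tilde fe^{-iy}&2\oint f\tilde f'-2i\oint f\tilde fx'&2\oint f\tilde f'&2i\oint f\tilde fx'
\end{array}$$
The rows add up to $-2\oint f\tilde f'$, $0$, $0$ and $4\oint f\tilde f'$, as required.\fin

\head{2.2. The renormalized forms.}
In \cite{fz} the constant mode of $x$ is uniform, and the other modes form a stationary Gaussian process with summable variances $\xi_n$. There $h=\frac12(a+b)$, where $a$ kills the vacuum $\Omega=1\otimes vac_p$, $b=a^*$, and
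$$[a(u),\alpha^\pm(u')]=[b(u),\alpha^\pm(u')]=\mp\delta(u-u')\alpha^\pm(u').$$
The first term of $J^\pm$ is ordered as $j^\pm=\frac i2(b\alpha^\pm+\alpha^\pm a)$.

Renormalization changes $\langle J^+(u)J^-(u')\rangle$ in two places. The product $\delta(u-u')^2$ becomes $\mu_2\delta(u-u')$. The term containing $[a,b]$ is absent in Theorems 4.2.a and 4.2.b of \cite{fz}, and is deleted in Theorem 4.3. The Hermitian form is defined only if the resulting correlator has finite Fourier coefficients, so we assume that it does.

\head{Theorem 2.1.} {\it For all $\kappa>0$, $p$, $\{\xi_n\}$ and $\{\mu_k\}$, the Hermitian forms of \cite[Theorems 4.2.a, 4.2.b, 4.3]{fz} are indefinite. More precisely, the scalar square $q_n$ of $J^-(e^{inu})\Omega$ satisfies $q_n\to+\infty$ and $q_{-n}=-\kappa n+o(n)$ as $n\to+\infty$.}

\head{Proof.} Put $t=u-u'$ and $\Gamma(t)=\langle\alpha^+(u)\alpha^-(u')\rangle=\sum_m\gamma_me^{imt}$. This function is continuous, even and positive definite, and $\Gamma(0)=1$. Thus $\gamma_m=\gamma_{-m}\ge0$.

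The term $\langle j^+j^-\rangle$ gives $-\frac14\mu_2\delta(t)$. Each of the two terms pairing $j^\pm$ with $\mp\kappa\p\alpha^\mp$ gives $\frac{i\kappa}2\delta'(t)$. The terms linear in $p$ cancel in pairs. Adding the remaining two terms, we get
$$-\langle J^+(u)J^-(u')\rangle=\frac{\mu_2}4\delta-i\kappa\delta'-\kappa^2\Gamma''+\Big(p^2+2\kappa\sum_{m>0}me^{imt}\Big)\Gamma .$$
Since $J^-(u)^*=-J^+(u)$, the number $q_n$ is the coefficient of $e^{int}$:
$$q_n=\frac{\mu_2}4+\kappa n+(\kappa^2n^2+p^2)\gamma_n+2\kappa\sum_{m>0}m\gamma_{m-n}.$$
In particular $q_n\ge\mu_2/4+\kappa n$. Finiteness of $q_0$ means that $\sum_{m>0}m\gamma_m<\infty$. Hence $n^2\gamma_n=o(n)$ and $\sum_{m>0}m\gamma_{m+n}\to0$, which gives the formula for $q_{-n}$.\fin

The variant with currents $E,F,H$ over the $ax+b$-algebra, which is indicated but not developed in \cite{fz}, is not considered here.

\head{2.3. The group cocycle.}
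Let $G$ be the group of diffeomorphisms of $\R$ generated by the flows of $\p_y$, $\cos y\,\p_y$ and $\sin y\,\p_y$. It is the universal cover of $SL(2,\R)$. The group $\mathcal G=C^\infty(S^1,G)$ is connected, and the flows $\exp v$, $v\in\mathfrak g$, give a chart near its identity. We regard $g\in\mathcal G$ as a diffeomorphism $(u,y)\mapsto(u,g(u,y))$ of $S^1\times\R$. It acts on $X$ by $gx=g[x]$. Put $\ell_g=\log g_y$, so that $\ell_{g_1g_2}=g_2^*\ell_{g_1}+\ell_{g_2}$.

Let $R(y)=\exp(ye)$, where $e=\frac12\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Denote the image of $g$ in $C^\infty(S^1,SL(2,\R))$ by the same letter. Then
$$g(u)R(y)=R(g(u,y))B_g(u,y),$$
where $B_g$ is upper triangular with diagonal $(e^{-\ell_g/2},e^{\ell_g/2})$. For maps $M_1,M_2:S^1\times\R\to SL(2,\R)$ put $\Theta(M_1,M_2)=\tr(M_1^{-1}dM_1\wedge dM_2M_2^{-1})$. Define
\begin{gather*}
\omega_g=\Theta(g,R)-\Theta(g^*R,B_g)=s_g(u,y)\,du\wedge dy,\\
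S(g,x)=2\oint du\int_0^{x(u)}s_g(u,y)\,dy,\qquad V(g,x)=e^{-i\kappa S(g,x)}W(\ell_g[x]).
\end{gather*}

\head{Proposition 2.2.} {\it The function $S$ is well defined on $\mathcal G\times X$. There is a smooth real function $c$ on $\mathcal G\times\mathcal G$, independent of $\kappa$ and $p$, such that
\begin{equation}\label{coc}
V(g_1,g_2x)V(g_2,x)=e^{i\kappa c(g_1,g_2)}V(g_1g_2,x).
\end{equation}
For $g=\exp tv$, the derivatives of $\ell_g$ and $S(g,x)$ at $t=0$ are $v_y$ and $A_v(x)$.}

\head{Proof.} Expanding the definition of $\Theta$ gives
$$\Theta(M_1,M_2)+\Theta(M_1M_2,M_3)=\Theta(M_1,M_2M_3)+\Theta(M_2,M_3).$$
Apply this to the three factorizations
$$g_1\cdot g_2\cdot R=g_1\cdot g_2^*R\cdot B_{g_2}=(g_1g_2)^*R\cdot g_2^*B_{g_1}\cdot B_{g_2}.$$
We have $\Theta(g_1,g_2)=0$, because both matrices depend only on $u$. Therefore
\begin{equation}\label{om}
\omega_{g_1g_2}-g_2^*\omega_{g_1}-\omega_{g_2}=\Theta(g_2^*B_{g_1},B_{g_2})=\tfrac12\,g_2^*d\ell_{g_1}\wedge d\ell_{g_2}.
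\end{equation}

Let $M(u)$ be the matrix corresponding to $v$. Then $R^{-1}MR=ve+B$ with $B$ upper triangular. Here $\tr(eM)=-f_0/2$ and $\tr e^2=-1/2$, so $\tr(eB)=(v-f_0)/2$. To first order in $t$,
$$s_{\exp tv}=t\,\p_u\big(\tr(eM)+\tr(eB)\big)=-\tfrac t2\hat v_u .$$
This gives the derivative of $S$. The derivative of $\ell_g$ is immediate.

The form $\omega_g$ is $2\pi$-periodic in $y$. By \eqref{om}, its integral over the torus is a homomorphism $\mathcal G\to\R$. Its derivative vanishes on every one-parameter subgroup, so it is zero. Thus $S(g,x+2\pi)=S(g,x)$.

Finally, $S(g,x)$ is the normalized integral over the graph of $x$ of the form $\vartheta_g=2(\int_0^ys_g)\,du$, and $d\vartheta_g=-2\omega_g$. By \eqref{weyl}, equation \eqref{coc} holds with $c$ equal to the corresponding integral of
$$\vartheta_{g_1g_2}-g_2^*\vartheta_{g_1}-\vartheta_{g_2}+g_2^*\ell_{g_1}\,d\ell_{g_2}.$$
This form is closed by \eqref{om}. So $c$ is the same for all smooth $x$, and \eqref{coc} extends to $X$ by continuity. Taking $x=0$ shows that $c$ is smooth.\fin

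\section{A quasi-invariant measure on loops}

\noindent{\bf 3.1. Gaussian calculus.}
We recall some facts from \cite[Chapter 1]{nua}. Let $z_1,z_2,\dots$ be independent standard Gaussian variables. Let $\mathfrak h$ be the Hilbert space with orthonormal basis $e_1,e_2,\dots$, and let $DZ=\sum_k\p_{z_k}Z\,e_k$. For a separable Hilbert space $E$, the space $\DD(E)$ is the completion of the $E$-valued polynomials in the norms
$$\|Z\|_{k,q}=\sum_{i\le k}\|D^iZ\|_{L_q},\qquad k\ge0,\quad 2\le q<\infty .$$
Products are continuous in these norms, by H\"older's inequality, and the chain rule holds. The adjoint $D^*$ is a continuous map $\DD(\mathfrak h\otimes E)\to\DD(E)$, and
\begin{equation}\label{div}
D^*e_k=z_k,\qquad D^*(Z\tilde v)=ZD^*\tilde v-\langle DZ,\tilde v\rangle .
\end{equation}
Minkowski's inequality gives
\begin{equation}\label{mink}
\Big\|\sum_iZ_ie_i\Big\|_{k,q}^2\le C_k\sum_i\|Z_i\|_{k,q}^2 .
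\end{equation}

For a family of variables depending on a scale $\tau\in(0,1]$, we write $Z=\tO(\tau^\gamma)$ if $\|Z\|_{k,q}\le C_{k,q,\epsilon}\tau^{\gamma-\epsilon}$ for all $k,q$ and all $\epsilon>0$. Exponents add under multiplication and are preserved by $D^*$.

\head{3.2. Construction of the measure.}
Let $I$ run over the dyadic intervals of $[0,2\pi]$. An interval of generation $j\ge0$ has normalized length $|I|=2^{-j}$, endpoints $I_\pm$ and midpoint $m_I$. We shall often use that
\begin{equation}\label{sum}
\sum_I|I|^{2\gamma}<\infty\qquad\text{for }\gamma>1/2 .
\end{equation}
Let $\Lambda_I$ be the tent function of height $1$ on $I$. A continuous function on $S^1$ has the uniformly convergent expansion
$$f=f(0)+\sum_I(d_If)\Lambda_I,\qquad d_If=f(m_I)-\tfrac12\big(f(I_-)+f(I_+)\big).$$
Let $\Pi_rf$ be the partial sum over the generations $j<r^3$. It is the linear interpolation of $f$ on the grid of mesh $2^{-r^3}$.

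The \emph{block} with number $r\ge0$ consists of the generations $r^3\le j<(r+1)^3$. When $I$ and $r$ occur together in $\psi_r(m_I)$ or $\Pi_r\ell(m_I)$ below, $r$ is the block of $I$. Since $j-r^3=O(j^{2/3})$, we then have $2^{-r^3}=\tO(|I|)$.

Take independent standard Gaussian variables $\phi$, $\zeta_I$, $\eta_r$, and $\eta_{r,I}$ for $|I|>2^{-r^3}$. We write $e_I$ for the basis vector of $\mathfrak h$ corresponding to $\zeta_I$. Put
\begin{gather}
\psi_r=(r+1)\Big(\eta_r+\sum_{|I|>2^{-r^3}}|I|^{1/8}\eta_{r,I}\Lambda_I\Big),\qquad
\sigma_I=|I|^{3/4}e^{\psi_r(m_I)},\nonumber\\
x=\phi+\sum_I\sigma_I\zeta_I\Lambda_I .\label{x}
\end{gather}

\head{Proposition 3.1.} {\it i) $\sigma_I^{\pm1}=\tO(|I|^{\pm3/4})$.

\noindent ii) $x(u)-x(u')=\tO(|u-u'|^{3/4})$, and $\|x\|_{2/3}$ has finite moments of all orders.

\noindent iii) If $I,I'$ have generation $j$ and $|m_I-m_{I'}|\le2j|I|$, then $\sigma_{I'}/\sigma_I=1+\tO(|I|^{1/8})$.}

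\head{Proof.} The Gaussian variable $\psi_r(m_I)$ has variance $s^2\le C(r+1)^2=O(1+j^{2/3})$, and $\|D^ke^{\pm\psi_r(m_I)}\|_{L_q}=s^ke^{qs^2/2}$. This proves i).

Taking $q$ large in i) shows that \eqref{x} converges uniformly almost surely. In each generation at most two tents contribute to $x(u)-x(u')$. So its norms are at most
$$C\sum_j2^{-j(3/4-\epsilon)}\min(1,2^j|u-u'|).$$
This and Kolmogorov's continuity criterion give ii).

The same summation bounds the standard deviation of $\psi_r(u)-\psi_r(u')$ by $C(r+1)|u-u'|^{1/8}$, which gives iii).\fin

We define $\nu$ as the law of $x$ modulo $2\pi$. It is a measure on $X$, and the variables $\eta$ have been integrated out. For a function $Z$ of the Gaussian variables, $\E_XZ$ denotes its conditional expectation given the point $x\in X$.

\head{3.3. Quasi-invariance and ergodicity.}

\head{Proposition 3.2.} {\it For every $g\in\mathcal G$ the measures $g_*\nu$ and $\nu$ are equivalent.}

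\head{Proof.} We lift $g$ to a transformation $T$ of the Gaussian variables. Put $\ell=\ell_g[x]$, and let $T$ act by
\begin{gather*}
\phi\mapsto g(0,\phi),\qquad \eta_r\mapsto\eta_r+\frac{\ell(0)}{r+1},\qquad
\eta_{r,I}\mapsto\eta_{r,I}+\frac{|I|^{-1/8}d_I\ell}{r+1},\\
\zeta_I\mapsto\sigma_I^{-1}e^{-\Pi_r\ell(m_I)}d_I(gx).
\end{gather*}
Then $\psi_r\circ T=\psi_r+\Pi_r\ell$, and therefore $x\circ T=gx$.

Order the variables as follows. First comes $\phi$. Then, for $r=0,1,\dots$, come $\eta_r$ and the $\eta_{r,I}$, followed by the $\zeta_I$ of block $r$ in order of generation. The function $\Pi_r\ell$ depends only on $\phi$ and the earlier blocks, so $T$ is triangular. Each component of $T$ is an increasing diffeomorphism of $\R$ in its own variable. The diagonal entries $\lambda_k$ of the Jacobian are $g_y(0,\phi)$ for $\phi$, $1$ for the variables $\eta$, and $e^{\epsilon_I}$ for $\zeta_I$, where
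$$\epsilon_I=(\ell-\Pi_r\ell)(m_I)=\tO(|I|^{3/4}).$$
The $\epsilon_I$ are also uniformly bounded.

Write $Tz=z+\Delta$. Taylor's formula at $(m_I,x(m_I))$ and Proposition 3.1 give
$$d_I(gx)=e^{\ell(m_I)}d_Ix+\tO(|I|^{3/2}).$$
Thus the $\zeta_I$-component of $\Delta$ is $(e^{\epsilon_I}-1)\zeta_I+\tO(|I|^{3/4})=\tO(|I|^{3/4})$. The $\eta_{r,I}$-component is $(r+1)^{-1}\tO(|I|^{5/8})$. The $\eta_r$-component is at most $C(r+1)^{-1}$, and the $\phi$-component is bounded. By \eqref{sum},
$$\E|\Delta|^2+\E\sum_I\epsilon_I^2<\infty .$$

Let $P_n$ be the law of the first $n$ variables. Change of variables and the identity $\E z_k\Delta_k=\E(\lambda_k-1)$ show that the relative entropy of $T_*P_n$ with respect to $P_n$ is
$$\E\sum_{k\le n}\big(\tfrac12\Delta_k^2+z_k\Delta_k-\log\lambda_k\big)=\E\sum_{k\le n}\big(\tfrac12\Delta_k^2+\lambda_k-1-\log\lambda_k\big).$$
This is bounded in $n$. Hence the martingale $dT_*P_n/dP_n$ is uniformly integrable, and the image of the Gaussian measure under $T$ is absolutely continuous with respect to that measure. So $g_*\nu\ll\nu$. The same holds for $g^{-1}$.\fin

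To pass between smooth functions and tents we use the norm
$$\|f\|_*^2=f(0)^2+\sum_I|I|^{-8/5}(d_If)^2 .$$
Note that $\|f\|_*\le C\|f\|_{C^2}$.

\head{Proposition 3.3.} {\it For every $I$ and $\epsilon>0$ there is a smooth function $f$, supported in the interior of $I$, with
$$0\le f\le1,\qquad|f'|\le|I|^{-1},\qquad\sup|f-\Lambda_I|+\|f-\Lambda_I\|_*<\epsilon .$$
In particular, $\|f\|_{2/3}\le C|I|^{-2/3}$ and $\oint|f'|\,du\le1$.}

\head{Proof.} Mollify $\max(\Lambda_I-t,0)$ at a scale small enough to keep the support inside $I$, and put $\chi=f-\Lambda_I$. As $t\to0$ we have $\sup|\chi|\to0$, while the total variation of $\chi'$ stays bounded. The latter bound gives $\sum_{|I'|=2^{-j}}|d_{I'}\chi|\le C_I2^{-j}$. Hence
$$\|\chi\|_*^2\le C_I'\sum_j2^{3j/5}\min(2^{-j},\sup|\chi|),$$
which tends to zero by dominated convergence.\fin

\head{Proposition 3.4.} {\it Let $\Phi$ be a bounded measurable function on $X$. If $\Phi(x+f)=\Phi(x)$ almost everywhere for each smooth $f$, then $\Phi$ is constant almost everywhere.}

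\head{Proof.} Let $\nu_f$ be the law of $x+f$. Given the variables $\eta$, adding $f$ shifts $\phi$ by $f(0)$ and $\zeta_I$ by $\sigma_I^{-1}d_If$. So the total variation distance between $\nu_f$ and $\nu$ is at most
$$C\,\E\Big(f(0)^2+\sum_I\sigma_I^{-2}(d_If)^2\Big)^{1/2}\le C'\|f\|_* .$$
Let $f=t\Lambda_I$, and take smooth $f_n$ converging to $f$ uniformly and in $\|\cdot\|_*$. Then $\nu_{f_n}\to\nu_f$ in total variation. Approximate $\Phi$ in $L_1(\nu_f)$ by bounded functions continuous in the uniform topology. This shows that $\Phi(x+f_n)\to\Phi(x+f)$ in $L_1(\nu)$.

Thus $\Phi$ is invariant under translation of each of the coordinates $\phi$, $d_Ix$. The variable $\phi$ and the blocks of coordinates $d_Ix$ are independent, and each has a positive density. So $\Phi$ is almost surely unaffected by $\phi$ and by any finite number of blocks. It is constant by Kolmogorov's zero-one law.\fin

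\head{3.4. Integration by parts.}
For $v\in\mathfrak g$ put $\ell=v_y[x]$. Let $\tilde v$ be the infinitesimal form of the lift $T$. Its components along $\phi$, $\eta_r$, $\eta_{r,I}$, $\zeta_I$ are, in this order,
$$v(0,\phi),\qquad\frac{\ell(0)}{r+1},\qquad\frac{|I|^{-1/8}d_I\ell}{r+1},\qquad
\sigma_I^{-1}d_I(v[x])-\zeta_I\,\Pi_r\ell(m_I).$$

\head{Proposition 3.5.} {\it Let $v=f(u)P(y)$, where $f$ is smooth and $P$ is a real trigonometric polynomial. The constants below depend only on $k,q,P$.

\noindent i) $v[x]\in\DD(H^{1/2})$, and $\|v[x]\|_{k,q}\le C\|f\|_{2/3}$.

\noindent ii) If $v\in\mathfrak g$, then
\begin{equation}\label{main}
\Big\|\tilde v-\sum_I\sigma_I^{-1}P(x(m_I))(d_If)\,e_I\Big\|_{k,q}\le C\|f\|_{2/3},
\end{equation}
and the sum in \eqref{main} has norm at most $C\|f\|_*$. The last bound holds for any continuous $f$.

\noindent iii) For all $v\in\mathfrak g$ we have $\tilde v\in\DD(\mathfrak h)$ and $\langle Dx(u),\tilde v\rangle=v(u,x(u))$.}

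\head{Proof.} By Proposition 3.1,
\begin{equation}\label{incr}
v[x](u)-v[x](u')=\|f\|_{2/3}\,\tO(|u-u'|^{2/3}).
\end{equation}
The square of the $H^{1/2}$-norm of a function $\ell$ is equivalent to
$$\oint\ell^2+\oint\!\!\oint|\ell(u)-\ell(u')|^2|u-u'|^{-2}.$$
So i) follows from Minkowski's inequality.

For ii), apply \eqref{incr} to $\ell=fP'(x)$. The $\eta_{r,I}$-component of $\tilde v$ is then $(r+1)^{-1}\|f\|_{2/3}\tO(|I|^{13/24})$. Next, expanding the product about $m_I$ gives
\begin{align*}
d_I(fP(x))={}&P(x(m_I))\,d_If+f(m_I)\,d_IP(x)\\
&-\tfrac12\sum_\pm\big(f(I_\pm)-f(m_I)\big)\big(P(x(I_\pm))-P(x(m_I))\big).
\end{align*}
Also $d_IP(x)=P'(x(m_I))\sigma_I\zeta_I+\tO(|I|^{3/2})$. Therefore the $\zeta_I$-component of the difference in \eqref{main} is
$$\zeta_I(\ell-\Pi_r\ell)(m_I)+\|f\|_{2/3}\tO(|I|^{2/3})=\|f\|_{2/3}\tO(|I|^{2/3}).$$
Both $13/24$ and $2/3$ exceed $1/2$, so \eqref{main} follows from \eqref{mink} and \eqref{sum}. The bound on the sum follows from \eqref{mink} and $\|\sigma_I^{-1}\|_{k,q}\le C|I|^{-4/5}$.

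The identity in iii) holds at dyadic points by construction, and at all points by continuity.\fin

Let $X_n=\R^{2^n}/2\pi\mathbb{Z}(1,\dots,1)$ be the space of values of $x$ on the grid of mesh $2^{-n}$. Let $\E_n$ be the conditional expectation given these values. The group $\mathcal G$ acts on $X_n$, and $\p_v$ is a smooth bounded vector field there. The image $\nu_n$ of $\nu$ on $X_n$ has a smooth positive density, because the $\sigma_I^{-1}$ have all moments.

A \emph{cylinder function} is a function on some $X_n$ that is bounded together with all its derivatives and takes values in a finite-dimensional subspace of $E$. These functions are dense in $L_q(\nu;E)$ for $q<\infty$. For them, Proposition 3.5 gives
\begin{equation}\label{ibp}
\int\p_v\Phi\,d\nu=\E\langle D\Phi,\tilde v\rangle=\int\Phi\beta_v\,d\nu,\qquad\beta_v=\E_XD^*\tilde v .
\end{equation}
Hence $\p_v$ is closable in the Fr\'echet space $\bigcap_{q<\infty}L_q(\nu;E)$. We keep the notation $\p_v$ for its closure, and let $\mathcal S(E)$ be the common domain of all finite products of these operators. The Leibniz rule for bounded bilinear maps and formula \eqref{ibp} pass to the closure.

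\head{Proposition 3.6.} {\it i) If $Z\in\DD(E)$, then $\E_XZ\in\mathcal S(E)$ and
\begin{equation}\label{cond}
\p_v\E_XZ=\beta_v\,\E_XZ-\E_XD^*(Z\tilde v).
\end{equation}
ii) For $w\in\mathfrak g$ we have $\beta_w,A_w\in\mathcal S(\R)$ and $w_y[x]\in\mathcal S(H^{1/2})$. The derivatives of the last two are given by the chain rule.

\noindent iii) On $\mathcal S(E)$ the operators $L_v=-\p_v+\frac12\beta_v$ are skew-symmetric and linear in $v$, and $[L_v,L_w]=-L_{[v,w]}$.}

\head{Proof.} i) For a scalar cylinder function $\Phi$ we have $\E(Z\p_v\Phi)=\E(\Phi D^*(Z\tilde v))$. In the sense of distributions on $X_n$, this says that
$$\p_v\E_nZ=\E_n\beta_v\cdot\E_nZ-\E_nD^*(Z\tilde v).$$
Project to finite-dimensional subspaces of $E$, cut off and mollify. By Friedrichs' lemma on mollifiers, $\E_nZ$ lies in the domain of the closure. Martingale convergence in every $L_q$ now gives \eqref{cond}. The right side of \eqref{cond} is a sum of products of functions of the same kind, so the argument can be iterated.

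ii) All three functions have the form $\E_XZ$. If $Z$ is itself a function on $X$, then \eqref{div} turns \eqref{cond} into $\p_vZ=\E_X\langle DZ,\tilde v\rangle$. Now apply Proposition 3.5 iii).

iii) The formal adjoint of $\p_v$ on $\mathcal S(E)$ is $\p_v^*=-\p_v+\beta_v$, so $L_v=\frac12(\p_v^*-\p_v)$ is skew-symmetric. Suppose that a polynomial $Q$ in the operators $\p_v$ vanishes on cylinder functions. By density $Q^*$ vanishes on $\mathcal S(E)$, and hence so does $Q$. This gives linearity in $v$ and $[\p_v,\p_w]=\p_{[v,w]}$. Applying the adjoint identity to the function $1$ gives $\beta_{[v,w]}=\p_v\beta_w-\p_w\beta_v$. The commutation relation follows.\fin

By Proposition 3.2, the formula
$$U(g)\Phi=(dg_*\nu/d\nu)^{1/2}\,\Phi\circ g^{-1}$$
defines a unitary representation of $\mathcal G$ on $L_2(\nu;E)$.

\head{Proposition 3.7.} {\it The representation $U$ is strongly continuous. For $\Phi\in\mathcal S(E)$, the derivative of $U(\exp tv)\Phi$ at $t=0$ exists in $L_2$ and equals $L_v\Phi$.}

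\head{Proof.} Let $U_n$ be the analogous representation for $\nu_n$, and let $\Phi$ be a cylinder function. For large $n$, differentiation on $X_n$ gives
$$U_n(\exp tv)\Phi-\Phi=\int_0^tU_n(\exp sv)\E_nL_v\Phi\,ds .$$
The density $dg_*\nu_n/d\nu_n=\E_n(dg_*\nu/d\nu)$ converges in $L_1$, so its square root converges in $L_2$. Thus the contractions $U_n(g)\E_n$ converge to $U(g)$ on cylinder functions, and hence strongly. In the limit,
$$U(\exp tv)\Phi-\Phi=\int_0^tU(\exp sv)L_v\Phi\,ds .$$
In particular $\|U(\exp v)\Phi-\Phi\|\le\|L_v\Phi\|\le C_\Phi\|v\|_{C^2}$ by Proposition 3.5. This proves strong continuity. The integral identity extends to $\mathcal S(E)$ by closure and gives the derivative.\fin

\section{Unitary representations of $\asl$}

\noindent{\bf 4.1. Construction of the representations.}
Put
$$\mathcal H_{\kappa,p}=L_2(\nu;F_{\kappa,p}),\qquad\mathcal D=\bigcup_N\mathcal S(F^N),\qquad\pi_{\kappa,p}(g)=U(g)V(g),$$
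where $V(g)$ is multiplication by the operator-valued function $V(g,x)$ of Section 2.3. The subspace $\mathcal D$ is dense and contains $\Omega=1\otimes vac_p$.

\head{Theorem 4.1.} {\it Let $\kappa>0$ and $p\in\R$.

\noindent i) The currents \eqref{J} preserve $\mathcal D$, are skew-symmetric for $v\in\mathfrak g$, and satisfy
\begin{equation}\label{rel}
[J(v),J(w)]=-J([v,w])+2i\kappa\oint(f_1d\tilde f_1+f_2d\tilde f_2-f_0d\tilde f_0).
\end{equation}
Thus $\mathcal D$ is a unitary $\asl$-module with central charge $\kappa$. All correlators $\langle\Omega,J(v_1)\cdots J(v_n)\Omega\rangle$ are finite.

\noindent ii) The operators $\pi(g)=\pi_{\kappa,p}(g)$ are unitary and strongly continuous in $g\in\mathcal G$. They satisfy
$$\pi(g_1)\pi(g_2)=e^{i\kappa c(g_1,g_2)}\pi(g_1g_2),\qquad
\frac d{dt}\Big|_{t=0}\pi(\exp tv)\Psi=J(v)\Psi\quad(\Psi\in\mathcal D).$$}

\noindent{\bf Proof.} i) Invariance of $\mathcal D$ and skew-symmetry follow from Proposition 3.6 and the Leibniz rule. We have $\p_v(w_y[x])-\p_w(v_y[x])=[v,w]_y[x]$. Together with \eqref{weyl}, this shows that $[J(v),J(w)]+J([v,w])$ equals $i\kappa$ times the left side of Proposition 2.1.

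ii) The multiplication law is \eqref{coc}. Continuity follows from Proposition 3.7 and dominated convergence for $V$. With $g_t=\exp tv$, write
$$\frac{\pi(g_t)-1}t\Psi=U(g_t)\frac{V(g_t)-1}t\Psi+\frac{U(g_t)-1}t\Psi .$$
The last term tends to $L_v\Psi$. By Proposition 2.2, $t^{-1}(V(g_t,x)-1)\Psi(x)$ tends to $-i(\rho(v_y[x])+\kappa A_v(x))\Psi(x)$ for each $x$. Since $\|(W(\ell)-1)\Psi(x)\|\le\|\rho(\ell)\Psi(x)\|$, this quotient is dominated by $C(1+\|x\|_{2/3})\|\Psi(x)\|$. So it converges in $L_2$.\fin

In terms of the fields \eqref{JFZ}, the relations \eqref{rel} are\footnote{The last relation is printed in \cite{fz} with the opposite sign. The sign given here follows from $[h,\alpha^\pm]=\mp\alpha^\pm$.}
\begin{gather*}
[J^+(u),J^-(u')]=iJ^3(u')\delta(u-u')+4i\kappa\delta'(u-u'),\qquad[J^\pm(u),J^\pm(u')]=0,\\
[J^3(u),J^3(u')]=-8i\kappa\delta'(u-u'),\qquad[J^3(u),J^\pm(u')]=\mp2iJ^\pm(u')\delta(u-u').
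\end{gather*}
The center of $G$ acts trivially. So $\pi_{\kappa,p}$ is also a projective representation of the identity component of $C^\infty(S^1,SL(2,\R))$.

A smooth $2$-cocycle on $\R$ is a smooth coboundary. Hence, for a smooth real function $\lambda$ with $\lambda(0)=\lambda'(0)=0$, the operators $e^{i\lambda(t)}\pi(\exp tv)$ form a unitary group. Its skew-adjoint generator $\mathbf J(v)$ extends $J(v)$.

\head{4.2. Recovering the multiplication operators.}
Fix $u_0\in(0,2\pi)$, and let $P$ be one of the functions $1$, $2+\cos y$, $2+\sin y$. Put $P_0=P(x(u_0))$. For large $j$, let $I_1,\dots,I_{2j}$ be consecutive intervals of generation $j$ with $u_0\in I_1$. Let $f_i$ be the function given by Proposition 3.3 for $I_i$ and $\epsilon=1$, and put $v_i=f_i(u)P(y)$.

The first $j$ intervals define an operator, and the other $j$ define a function. Let $N_{P,j}$ be the nonnegative self-adjoint operator associated with the closed, densely defined form $\frac4j\sum_{i\le j}\|\mathbf J(v_i)\Psi\|^2$. On $\mathcal D$ it equals $-\frac4j\sum_{i\le j}J(v_i)^2$. Let
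$$Y_j(x)=\frac1j\sum_{i=j+1}^{2j}(d_{I_i}x)^2 .$$
This function on $X$ estimates the squared amplitude of $x$ near $u_0$.

\head{Proposition 4.1.} {\it For every cylinder function $\Psi$ with values in some $F^N$,
$$Y_jN_{P,j}\Psi\to P_0^2\Psi\quad\text{in }\mathcal H_{\kappa,p}\quad\text{as }j\to\infty .$$}

\noindent{\bf Proof.} Write $\tau=2^{-j}$, $\sigma=\sigma_{I_1}$, $\zeta_i=\zeta_{I_i}$, $\beta_i=\beta_{v_i}$ and $Y=Y_j$. The symbol $o(1)$ denotes a variable that tends to zero in every $L_q$, $q<\infty$, uniformly in $i\le j$.

\emph{Step 1: the leading term of $\tilde v_i$.} Since $\|f_i-\Lambda_{I_i}\|_*\le1$ and $\|f_i\|_{2/3}\le C\tau^{-2/3}$, Proposition 3.5 gives
$$\tilde v_i=\sigma_{I_i}^{-1}P(x(m_{I_i}))\,e_{I_i}+\tO(\tau^{-2/3}).$$
By Proposition 3.1, the coefficient differs from $\sigma^{-1}P_0$ by $\tO(\tau^{-5/8})$. Moreover, $\sigma$ does not depend on $\zeta_i$, and $\p_{\zeta_i}P_0=\tO(\tau^{3/4})$. So \eqref{div} and the continuity of $D^*$ give
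\begin{equation}\label{lead}
\begin{aligned}
D^*\tilde v_i&=\sigma^{-1}P_0\zeta_i+\tO(\tau^{-2/3}),\\
D^*\big((D^*\tilde v_i)\tilde v_i\big)&=\sigma^{-2}P_0^2(\zeta_i^2-1)+\tO(\tau^{-17/12}).
\end{aligned}
\end{equation}

\emph{Step 2: conditioning on the loop.} We have $Y=\tO(\tau^{3/2})$. Proposition 3.1 iii) and the law of large numbers give $Y/\sigma^2=1+o(1)$. Hence the function $d_{I_i}x/\sqrt Y$ on $X$ differs from $\zeta_i$ by a variable that tends to zero in probability, uniformly in $i$.

Truncate this function at a large fixed level, and use the inequality $\|Z-\E_XZ\|_{L_q}\le2\|Z-\Phi\|_{L_q}$, valid for any function $\Phi$ on $X$. Letting first $j$ and then the level tend to infinity, we obtain
$$\E_X\zeta_i=\zeta_i+o(1),\qquad\E_X(\zeta_i^2)=\zeta_i^2+o(1).$$
Multiply the two lines of \eqref{lead} by $\sqrt Y$ and $Y$ respectively. In both lines the error has $L_q$-norm $O(\tau^{1/12-\epsilon})$. Since $Y$ and $P_0$ are functions on $X$, applying $\E_X$ gives
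$$\sqrt Y\beta_i=P_0\zeta_i+o(1),\qquad Y\,\E_XD^*\big((D^*\tilde v_i)\tilde v_i\big)=P_0^2(\zeta_i^2-1)+o(1).$$
By \eqref{cond},
$$L_{v_i}^21=\tfrac14\beta_i^2-\tfrac12\p_{v_i}\beta_i=\tfrac12\E_XD^*\big((D^*\tilde v_i)\tilde v_i\big)-\tfrac14\beta_i^2 .$$
Therefore
\begin{equation}\label{vac}
-4Y\,L_{v_i}^21=P_0^2(2-\zeta_i^2)+o(1).
\end{equation}

\emph{Step 3: the remaining terms.} Put $K_i=J(v_i)-\frac12\beta_i$. Then
$$J(v_i)^2\Psi=(L_{v_i}^21)\Psi+\beta_iK_i\Psi+K_i^2\Psi .$$
For $v=v_i$, the functions $\p_v\Psi$, $\p_v^2\Psi$, $A_v$ and $\p_vA_v$ are bounded in every $L_q$ uniformly in $i,j$, because $|f_i|\le1$ and $\oint|f_i'|\,du\le1$. By Proposition 3.5 i), the norms of $v_y[x]$ and $\p_v(v_y[x])=(vv_{yy})[x]$ in $L_q(\nu;H^{1/2})$ are $O(\tau^{-2/3})$ and $O(\tau^{-4/3})$. So the $L_q$-norms of $K_i\Psi$ and $K_i^2\Psi$ are $O(\tau^{-2/3})$ and $O(\tau^{-4/3})$. It follows that $Y\beta_iK_i\Psi$ and $YK_i^2\Psi$ are $o(1)$.

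By \eqref{vac}, we are left with
$$YN_{P,j}\Psi=P_0^2\,\frac1j\sum_{i\le j}(2-\zeta_i^2)\,\Psi+o(1).$$
The law of large numbers completes the proof.\fin

The function $Y_j$ is not yet known to be affiliated with the algebra generated by the representation. However, it does not depend on $P$, so it can be cancelled.

\head{Proposition 4.2.} {\it For any $p,p'\in\R$, the von Neumann algebra $\mathcal M$ generated by $(\pi_{\kappa,p}\oplus\pi_{\kappa,p'})(\mathcal G)$ contains multiplication by every function in $L_\infty(\nu)$.}

\head{Proof.} Define $N_{P,j}$ on the direct sum. A unitary operator in the commutant of $\mathcal M$ preserves its quadratic form, so $N_{P,j}$ is affiliated with $\mathcal M$.

For $i\le j$, the flow of $v_i$ does not change $x$ on $I_{j+1}\cup\dots\cup I_{2j}$. Hence bounded functions of $Y_j$ commute with $\pi(\exp tv_i)$, and $Y_j$ commutes strongly with $N_{P,j}$. Their joint spectral calculus defines a nonnegative self-adjoint product $Y_jN_{P,j}$.

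By Proposition 4.1, these products converge to the bounded operator $P_0^2$ on a dense subspace. Convergence on a core of the limit implies strong resolvent convergence, and then strong convergence of bounded continuous functions of the operators \cite[Theorems VIII.25 and VIII.20]{rs}. The spectrum of $P_0^2$ lies in $[1,9]$. So, by a cutoff near zero, the same holds for the bounded function $\lambda\mapsto\lambda^{it}$, with $0^{it}=0$. Thus $(Y_jN_{P,j})^{it}\to P_0^{2it}$ strongly for each real $t$.

Since $Y_j>0$ almost everywhere,
$$N_{1,j}^{-it}N_{P,j}^{it}=(Y_jN_{1,j})^{-it}(Y_jN_{P,j})^{it}\longrightarrow P(x(u_0))^{2it}$$
strongly. The left side belongs to $\mathcal M$. Hence $\mathcal M$ contains $\cos x(u_0)$ and $\sin x(u_0)$ for all $u_0\in(0,2\pi)$. These functions generate the $\sigma$-algebra of $X$.\fin

\head{4.3. Irreducibility.}

\head{Theorem 4.2.} {\it Let $\kappa>0$. A bounded operator intertwining $\pi_{\kappa,p}$ with $\pi_{\kappa,p'}$ is a scalar if $p=p'$ and is zero otherwise. Thus the representations $\pi_{\kappa,p}$, $p\in\R$, of central charge $\kappa$ are irreducible and pairwise inequivalent.}

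\head{Proof.} By Proposition 4.2, an intertwiner $T$ commutes with $L_\infty(\nu)$. It is therefore given by a bounded measurable family of operators $T(x):F_{\kappa,p}\to F_{\kappa,p'}$. The phase $S(g,x)$ does not depend on $p$. So for each $g\in\mathcal G$ and almost every $x$,
\begin{equation}\label{int}
T(gx)W(\ell_g[x])=W(\ell_g[x])T(x).
\end{equation}
For a translation $g(u,y)=y+f(u)$ we have $\ell_g=0$, and hence $T(x+f)=T(x)$. Proposition 3.4, applied to the matrix elements, shows that $T(x)$ is almost everywhere a constant operator $T_0$.

Let $\mathcal L$ be the set of real $\ell\in H^{1/2}$ with $T_0W(\ell)=W(\ell)T_0$. It is a closed additive subgroup. Choose one loop $x$ such that \eqref{int} holds with $T_0$ for all $g$ in a countable dense subset of $\mathcal G$. By continuity, $\ell_g[x]\in\mathcal L$ for all $g$. Consequently $\mathcal L$ contains
$$\lim_{n\to\infty}n\,\ell_{\exp(v/n)}[x]=v_y[x]=f_2\cos x-f_1\sin x$$
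for all smooth $f_1,f_2$.

Given a smooth $\ell$, let $f_2\to\ell\cos x$ and $f_1\to-\ell\sin x$ in $C^{3/5}$. This shows that $\ell\in\mathcal L$. Hence $T_0$ intertwines all the operators $W(\ell)$. For constant $\ell$ we get $(e^{-ip\ell}-e^{-ip'\ell})T_0=0$, so $T_0=0$ unless $p=p'$. If $p=p'$, then $T_0$ is a scalar, because the Fock module is irreducible.\fin

The automorphism of $\mathcal G$ induced by $u\mapsto-u$ changes the sign of the central term in \eqref{rel}. So Theorems 4.1 and 4.2 give irreducible unitary representations for every nonzero real central charge.

The dyadic grid breaks rotation symmetry, and we do not claim that the rotations of $S^1$ are implemented in $\mathcal H_{\kappa,p}$. Averaging the correlators of the modes over rotations preserves positivity and the commutation relations. It therefore gives a unitary module with rotation-invariant correlators, though we do not assert that this module is irreducible. We also leave open how the $\pi_{\kappa,p}$ are related to the braided tensor category proposed in \cite{fz}.

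\end{document}
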